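\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\CAT}{\operatorname{CAT}}
\newcommand{\PD}[2]{\operatorname{PD}^{#1}_{#2}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Poincar\'e duality groups without free subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that over every field there are Tarski monsters, both torsion-free and torsion, which are $4$-dimensional Poincar\'e duality groups and have property (T). It follows that the Tits alternative, which holds for Poincar\'e duality groups of dimension $2$, fails over every field in every dimension $n\geq 4$. Our groups act freely and cocompactly on complex surfaces that are acyclic away from a single prime.
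\end{abstract}

\maketitle

\section{Introduction}

In dimension $2$ the Poincar\'e duality groups are well understood. Those over $\Z$ are the fundamental groups of closed aspherical surfaces, by the work of Eckmann, M\"uller and Linnell \cite{EM,EL}, and Bowditch \cite{Bow} proved that those over a field are virtually of this form. Much of the difficulty of Bowditch's theorem comes from groups with very few subgroups. Nothing in the definition visibly forbids an infinite torsion group, or a \emph{Tarski monster}, by which we mean an infinite simple group all of whose proper subgroups are cyclic. Kielak and Kropholler used an isoperimetric inequality to give a short proof of the following.

\begin{thm}[\cite{KK}]\label{KK thm}
A $2$-dimensional Poincar\'e duality group over a commutative ring is either amenable or non-elementary hyperbolic. In particular, it is amenable or contains a non-abelian free subgroup.
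\end{thm}

The first assertion fails from dimension $3$ onwards, because of subgroups isomorphic to $\Z^2$. The second, which following \cite{KK} we call the \emph{Tits alternative}, is not affected by such subgroups. Since the isoperimetric inequality of \cite{KK} holds in every dimension, it is natural to ask whether the alternative does too.

In dimension $3$ there are partial positive results \cite{BoBo}, but Hillman \cite{Hil} points out that even Tarski monsters have not been excluded. In higher dimensions the reflection trick produces Poincar\'e duality groups which are not finitely presented \cite{Dav}, or which contain Tarski monsters \cite{Sap}. The monsters appear there only as subgroups, and the ambient groups have plenty of free subgroups. In the other direction, Olshanskii \cite{Ols} constructed monsters as quotients of hyperbolic groups, and Fournier-Facio and Sun \cite{FFS} showed how to control the higher homology of such quotients. These constructions add infinitely many relators and do not preserve duality. We know of no earlier example, in any dimension or over any ring, of a non-amenable Poincar\'e duality group without free subgroups, or of an infinite torsion Poincar\'e duality group. Here we show that both exist.

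\begin{thm}\label{main}
For every sufficiently large prime $q$ there are groups $G_1$ and $G_2$ with the following properties.
\begin{enumerate}
\item Both are oriented $4$-dimensional Poincar\'e duality groups over $\Z[1/q]$.
\item Both are infinite, simple, and have Kazhdan's property (T).
\item Every non-trivial proper subgroup of $G_1$ is infinite cyclic.
\item Every proper subgroup of $G_2$ is a finite cyclic $q$-group.
\end{enumerate}
\end{thm}

\begin{cor}\label{main cor}
For every field $\F$ and every $n\geq 4$ there is a torsion-free oriented $n$-dimensional Poincar\'e duality group over $\F$ which is not amenable and has no non-abelian free subgroup.
\end{cor}

Thus, over a field, $3$ is the only dimension in which the Tits alternative remains undecided. We do not obtain examples over $\Z$, and our groups are not finitely presented; see Remark \ref{limits}.

The groups are quotients $\Gamma/N$, where $\Gamma$ is the fundamental group of a negatively curved compact complex surface and $N$ is acyclic over $\Z[1/q]$. Such a quotient inherits duality from $\Gamma$. We impose the relations of a monster one at a time. Each new relator contributes to the first homology of the kernel. We remove this contribution by finding a surface which the relator bounds, and killing the fundamental group of that surface as well. This creates more first homology but no higher homology, and in the limit nothing is left. The main work, done in Section \ref{sec surfaces}, is to find surfaces with prescribed boundary which satisfy a small cancellation condition.

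Passing to quotients by acyclic subgroups is an idea familiar from the work of Leary \cite{Lea} and Brown--Leary \cite{BL}, which builds on that of Bestvina--Brady \cite{BeBr}. Our use of random labellings is modelled on Gromov's \cite{Gro}, as developed in \cite{AD}. The complex surface is a quotient of one of Hirzebruch's \cite{Hir}, and we use its branch locus in the spirit of Gromov--Thurston \cite{GT}.

\section{Small cancellation}

\begin{dfn}
A group is \emph{tame} if it is non-elementary hyperbolic, it has no element of order $2$, and all its virtually cyclic subgroups, including the finite ones, are cyclic.
\end{dfn}

Torsion-free non-elementary hyperbolic groups are tame. In a tame group the centraliser of a non-trivial element is cyclic, and every non-cyclic subgroup is non-elementary.

Let a tame group $Q$ act properly and cocompactly on a $\delta$-hyperbolic graph $X$. Let $K_1,\dots,K_j$ be infinite torsion-free quasi-convex subgroups. Write $Y_i$ for the union of the geodesics joining limit points of $K_i$, and $K_i^+$ for the stabiliser of $Y_i$. We assume that for each $i$ either $K_i^+=K_i$, or $K_i^+$ is cyclic and $K_i$ has odd index in it. Let $T$ be the least stable translation length of a non-trivial element of some $K_i$. Let $\Delta$ be the supremum of the diameters of the intersections of the $100\delta$-neighbourhoods of $Y_i$ and $gY_{i'}$, where $i\neq i'$ or $g\notin K_i^+$. Finally, let $E$ be the normal closure of the $K_i$, and put $Q'=Q/E$.

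\begin{thm}\label{sc}
There is a universal constant $\epsilon_0>0$ with the following property. Let $F\subseteq Q$ be finite. If $\Delta\leq\epsilon_0T$ and $T$ is large enough in terms of $Q$, $X$ and $F$, then:
\begin{enumerate}
\item $Q'$ is tame, and $F$ and the groups $K_i^+/K_i$ inject into it;
\item $E$ is a free product of conjugates of the $K_i$, with one factor for each $i$ and each coset in $Q/K_i^+E$;
\item every element of finite order in $Q'$ is the image of an element of finite order, or is conjugate into some $K_i^+/K_i$;
\item if $u\in F$ is non-trivial, and either $u$ has finite order or $K_i^+=K_i$ for all $i$, then the centraliser of $u$ maps onto the centraliser of its image.
\end{enumerate}
\end{thm}

\begin{proof}
This is the geometric small cancellation theory of Delzant--Gromov \cite{DG}. We recall what is proved in \cite{Cou} and \cite[Section 5]{DGO}, and deduce our formulation.

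Fix a large universal $\rho_0$, rescale $X$ so that $T=4\pi\sinh\rho_0$, and attach a hyperbolic cone of radius $\rho_0$ along a small neighbourhood of each translate of each $Y_i$. If $\delta/T$ and $\Delta/T$ are below a universal threshold, then the resulting space $\dot X$ and its quotient $\bar X=\dot X/E$ are $\delta_1$-hyperbolic, for a universal $\delta_1$ much smaller than $\rho_0$, and $Q'$ acts properly and cocompactly on $\bar X$. The map $\dot X\to\bar X$ is a covering away from the apices, and it is isometric on the balls of radius $\rho_0/20$ centred at least $\rho_0/2$ away from them. The stabilisers of apices in $Q'$ are the conjugates of the $K_i^+/K_i$, and a finite subgroup fixing no apex is the isomorphic image of a finite subgroup of $Q$. This gives (3).

The conjugates of the $K_i$ form a very rotating family. By \cite[Theorem 5.3]{DGO}, the group generated by such a family is a free product of some of its members, and each of its elliptic elements lies in a member. Distinct factors are not conjugate in $E$. Applying the statement about elliptic elements to the subfamily of $E$-conjugates of the factors shows that every $E$-orbit of apices contributes a factor. This is (2).

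Enlarge $F$ so that it contains $1$, a non-trivial commutator, a representative of every conjugacy class of torsion elements, and all powers of its own torsion elements. For large $T$ the elements of $F$ move a base point $x\in X$ by at most $\delta_1$, so $F$ injects. A non-trivial element of $Q'$ fixing an apex has odd order, so one of its powers rotates the cone through an angle of at least $\pi$. This power moves each point by nearly twice its distance from the apex. Hence the centraliser of the element fixes the apex and is finite. It also follows that for $u$ as in (4) the image $\bar u$ fixes no apex.

Let $\bar v$ commute with such a $\bar u$. Then $\bar u$ moves $\bar x$ and $\bar v\bar x$ by at most $\delta_1$, and so it moves each point of a geodesic between them by a small multiple of $\delta_1$. The apices are $2\rho_0$ apart and none is fixed, so the geodesic stays $\rho_0/2$ away from them. The thin quadrilateral between the geodesic and its translate therefore lifts to $\dot X$, giving a lift $v$ of $\bar v$ with $uvx=vux$. As $E$ acts freely on $X$, we obtain (4).

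We have now seen that $Q'$ is a non-abelian hyperbolic group, that its finite subgroups are cyclic of odd order, and that its non-trivial torsion elements have finite centralisers. So it is tame.
\end{proof}

We call $Q\to Q'$ a \emph{step}, and say that it \emph{respects} $F$. A step is \emph{free} if every $K_i$ is a free group and $K_i^+=K_i$.

We will find the subgroups $K_i$ at random. Let $\Pi$ be a group with a symmetric generating set of at most $d$ elements, where $d\geq2$. Let $\Gamma$ be a normal subgroup of finite index, let $Q=\Gamma/N$ be tame, and let $X$ be the Schreier graph on $N\backslash\Pi$. The group $Q$ acts on $X$ on the left with $|\Pi:\Gamma|$ orbits of vertices, and $\Pi$ acts on the vertices on the right.

\begin{dfn}
Let an infinite torsion-free group $K$ act freely and cocompactly on a connected graph $Z$. A \emph{labelling} of $(Z,K)$ consists of a $K$-invariant function $\omega$ from oriented edges to $\Pi$, inverted by reversing the edge, a homomorphism $\phi\colon K\to Q$, and a $\phi$-equivariant map $f$ from the vertices of $Z$ to those of $X$, such that $f(v)=f(u)\omega(e)$ for each edge $e$ from $u$ to $v$. The label of a path is the product of the labels of its edges.

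Given several pairs $(Z_i,K_i)$, we say that geodesics $\gamma$ in $Z_i$ and $\gamma'$ in $Z_{i'}$ are \emph{$\ell$-far} if both have length at most $\ell$, and either $i\neq i'$, or the initial vertex of $\gamma'$ is more than $20\ell$ from the $K_i$-orbit of that of $\gamma$.
\end{dfn}

\begin{prop}\label{random}
For all $L\geq1$ and $\kappa>0$ there is $\epsilon=\epsilon(L,\kappa)>0$ with the following property. Suppose that for infinitely many $r$ we are given pairs $(Z_i,K_i)$ with random labellings, and that for some $C$ independent of $r$ the following hold.
\begin{enumerate}
\item[(a)] There are at most $C$ pairs, each $Z_i$ is $C$-hyperbolic, each $K_i\backslash Z_i$ has at most $d^{\epsilon r}$ vertices, and non-trivial elements of $K_i$ move every vertex by at least $r$.
\item[(b)] The label of a geodesic of length $t\leq r/100$ has word length at most $Lt+C$.
\item[(c)] Let $1\leq\ell\leq r/100$, let $\gamma$ be a geodesic of length $t\leq \ell$, and let $\gamma'$ be empty or $\ell$-far from $\gamma$. Then for all vertices $x,y$ of $X$,
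\[
\Prob\big(x\,\omega(\gamma)=y\ \big|\ \omega(\gamma')\big)\leq Cd^{-\kappa t}.
\]
\end{enumerate}
Then for every finite $F\subseteq Q$, with probability tending to $1$ as $r\to\infty$, the maps $\phi_i$ are injective, and their images equal the stabilisers $K_i^+$ and define a step that respects $F$.
\end{prop}

\begin{proof}
Put $\rho=\eta r$, where $\eta>0$ is small in terms of $L$ and $\kappa$, and take $\epsilon$ much smaller than $\eta$ and $\kappa\eta$. Constants implied by $O(\cdot)$ depend only on $L$ and $\kappa$. Constants independent of $r$, such as $\delta$ and $C$, are eventually much smaller than $\rho$. We omit the index $i$ where we can.

If $\dist(u,v)=t\in[\rho,r/100]$, then by (c) the probability that $\dist(fu,fv)\leq\kappa t/2$ is at most $|\Pi:\Gamma|\,Cd^{1-\kappa t/2}$. There are at most $Cd^{2\epsilon r}$ orbits of such pairs, so with high probability this never happens. Rescale by $1/\rho$, and apply the local-to-global principle for quasi-geodesics and the Morse lemma \cite[Chapter 3]{CDP}. If $\eta$ is small, we find $\Lambda\geq1$, depending only on $L$ and $\kappa$, such that
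\[
\Lambda^{-1}\dist(u,v)-\Lambda\rho\leq\dist(fu,fv)\leq\Lambda\dist(u,v)+\Lambda\rho
\]
for all $u,v$, and such that every geodesic with endpoints within $100\delta$ of $Y$ lies within $\Lambda\rho$ of $f(Z)$. Hence $\phi$ is injective with quasi-convex image, and $T\geq r/(2\Lambda)$.

Put $t_0=7\Lambda\rho/\kappa$, $b=\Lambda t_0+3\Lambda\rho$ and $\ell=\Lambda(b+3\Lambda\rho)$. All three are $O(\rho)$. A \emph{coincidence} consists of $\ell$-far geodesics $[u,v]$ and $[u',v']$ with $\dist(u,v)\geq t_0$, and an element $g\in Q$ such that $gf(u')$ and $gf(v')$ are within $3\Lambda\rho$ of $f(u)$ and $f(v)$ respectively. For given geodesics, (c) bounds the probability of a coincidence by
\[
|\Pi:\Gamma|\,d^{6\Lambda\rho+2}\,Cd^{-\kappa t_0}=|\Pi:\Gamma|\,Cd^{2-\Lambda\rho}.
\]
There are at most $C^2d^{4\epsilon r}$ choices of endpoints up to the actions. So with high probability there are no coincidences.

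Now let $c$ be a geodesic of length at least $2b$ which lies within $\Lambda\rho$ of both $f(Z_i)$ and $gf(Z_{i'})$. For each $\tau$ choose $u_\tau$ and $u'_\tau$ with $f(u_\tau)$ and $gf(u'_\tau)$ within $\Lambda\rho$ of $c(\tau)$. By the choice of $b$, the distances $\dist(u_\tau,u_{\tau\pm b})$ and $\dist(u'_\tau,u'_{\tau\pm b})$ lie in $[t_0,\ell]$. As there are no coincidences, $i=i'$ and $\dist(k_\tau u'_\tau,u_\tau)\leq20\ell$ for some $k_\tau\in K$. For nearby $\tau$ and $\tau'$ the element $k_\tau^{-1}k_{\tau'}$ moves a vertex by $O(\rho)<r$. So $k_\tau=k$ is constant, and $g_1=g\phi(k)^{-1}$ moves every point of $c$ by $O(\rho)$.

Suppose that $g\notin\phi(K)$, so that $g_1\neq1$. We claim that $c$ has length $O(\rho)$. There is a constant $C'$, depending only on $Q$ and $X$, such that $\dist(x,g_1x)\geq2\dist(x,A)-C'$ for all $x$. Here $A$ is a geodesic axis if $g_1$ has infinite order, and a single point otherwise; in the second case we use that $g_1$ has finite centraliser. The claim follows at once if $A$ is a point.

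In the first case $c$ is boundedly close to $A$ except within $O(\rho)$ of its ends, and the stable translation length of $g_1$ is positive and $O(\rho)$. So some power $g_1^j$ shifts the middle part of $c$ along itself, up to bounded error, by an amount $b'=O(\rho)$ with $b'\geq20\Lambda\ell+4\Lambda\rho$. If the middle part is longer than $b+b'$, then $[u_{\tau+b'},u_{\tau+b'+b}]$ and $[u_\tau,u_{\tau+b}]$, together with $g_1^j$, form a coincidence. Indeed, the distance between their initial vertices exceeds $20\ell$ and is much smaller than $r$. This proves the claim.

Since $Y$ is unbounded, its stabiliser is $\phi(K)$. Moreover $\Delta=O(\eta r)$, which is less than $\epsilon_0T$ if $\eta$ is small.
\end{proof}

The next statement is due to Olshanskii \cite{Ols}. We include the short deduction because we need the quotient to be a step.

\begin{cor}\label{onto}
Let $H$ be a non-cyclic subgroup of a tame group $Q$, let $g\in Q$, and let $F$ be finite. There is a free step respecting $F$ that kills a single cyclic subgroup, generated by an element of $gH$. Hence finitely many free steps make $H$ surject.
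\end{cor}

\begin{proof}
Take $\Pi=\Gamma=Q$. As $H$ is not amenable, it carries a finitely supported symmetric probability measure $\mu$ of norm less than $1$ on $\ell^2(Q)$. Label one edge of a cycle of length $r$ by $g$, and the others independently according to $\mu$. Proposition \ref{random} applies to the universal cover of the cycle.
\end{proof}

We will need a spectral estimate that survives all further steps. It comes from a quantitative form of the usual proof that killing a labelled expander produces property (T); compare \cite{Sil,OW}.

\begin{cor}\label{gap}
For each $L\geq1$ there is $c=c(L)>0$ such that the following holds for all $m$ that are large in terms of $L$. Let $\Pi$ have a symmetric generating set of at most $d=m^2$ elements, and let $\Gamma$ be torsion-free and tame. Let $\mathcal N$ be a non-empty finite set of probability measures on $\Gamma$, each supported on elements of length at most $L$ and of norm at most $2/\sqrt m$ on $\ell^2(\Pi)$. Then finitely many free steps produce a quotient $\Gamma/N_1$ with property (T) such that, for every normal subgroup $N\supseteq N_1$ of infinite index in $\Gamma$, every $\nu\in\mathcal N$ has norm at most $m^{-c}$ on $\ell^2(N\backslash\Pi)$.
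\end{cor}

\begin{proof}
Let $\epsilon=\epsilon(2L,1/4)$, and choose a prime $k\equiv1\bmod 4$ between $m^{\epsilon/2}$ and $m^\epsilon$. By \cite{LPS} there are connected $(k+1)$-regular graphs $\Theta$ of arbitrarily large girth $r$, with at most $k^{2r}$ vertices, whose Markov operator $M$ has second largest eigenvalue at most $2/\sqrt k$. Take one copy of $\Theta$ for each $\nu\in\mathcal N$ and each $h$ in a transversal of $\Gamma$ in $\Pi$. Send its base vertex to $h$, and label its edges independently according to $\mu=\nu*\check\nu$, where $\check\nu(g)=\nu(g^{-1})$. Since $\|\mu\|\leq4/m\leq d^{-1/4}$, Proposition \ref{random} applies to the universal covers, with $Q=\Gamma$.

By the law of large numbers we may also assume that, in each copy, the empirical distribution of the labels of oriented edges is at most $(1+1/k)\mu$, and that of the labels of non-backtracking paths of length $2$ is at least $(1-1/k)\mu*\mu$.

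Let $\sigma$ be a unitary representation of the resulting quotient, let $\zeta$ be a vector, and put $A=\sigma(h\mu h^{-1})\geq0$. Send each vertex of $\Theta$ to $\sigma(hgh^{-1})\zeta$, where $g$ is the label of a path to it from the base vertex. This is well defined. Applying the inequality $1-M^2\leq(1+2/\sqrt k)(1-M)$ to this function gives
\[
(1-1/k)^2(1-A^2)\leq(1+2/\sqrt k)(1+1/k)(1-A).
\]
So for large $m$ the spectrum of $A$ lies in $[0,3/\sqrt k]\cup\{1\}$.

The support of each $h\mu h^{-1}$ generates a non-amenable subgroup of $\Gamma$. By respecting suitable commutators we keep all these subgroups non-abelian, and by Corollary \ref{onto} we make each of them surject. Call the result $\Gamma/N_1$. Now $1$ lies in the spectrum of $A$ only if $\sigma$ has a non-zero invariant vector, which gives property (T). Finally, $\nu$ acts on $\ell^2(N\backslash\Pi)$ as the sum of the operators $h\nu h^{-1}$ in the regular representation of $\Gamma/N$. So $\|\nu\|^2\leq3/\sqrt k$, and we may take $c=\epsilon/10$.
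\end{proof}

\section{The five-punctured sphere}

Let $P$ be the pure mapping class group of the sphere with five punctures, that is, the pure braid group on four strands modulo its centre. We use the following standard facts \cite{FM}. Each essential curve $v$ surrounds an arc joining two punctures $i,j$; we call $ij$ its \emph{type}. Disjoint curves have disjoint types, and the Dehn twists $T_v$ of a given type are conjugate. If the punctures lie on a circle, then the twists about the five arcs of the circle generate $P$, and each commutes with the two whose arcs are disjoint from its own. We call these five twists a \emph{pentagon}. The group $P$ is also generated by any five of the six standard pure braid generators. Its abelianisation is generated by the classes $e_{ij}$ of the twists, with defining relations
\[
\sum_{i<j\leq4}e_{ij}=0,\qquad e_{l5}=e_{ij}+e_{ik}+e_{jk}\quad\text{for }\{i,j,k,l\}=\{1,2,3,4\}.
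\]

Imposing $e_{12}=e_{13}$, $e_{14}=e_{34}$ and $e_{24}=e_{25}$ gives a surjection $\theta\colon P\to\Z^2$ with the following values.
\[
\begin{array}{c|c|c|c|c|c|c}
12,\,13&14,\,34&24,\,25&23&45&15&35\\\hline
(1,0)&(0,1)&(1,2)&(-3,-4)&(-1,-4)&(-2,-1)&(2,3)
\end{array}
\]
No two of these seven vectors are parallel. So disjoint curves have independent images, as do any two members of the pentagon of types $12,23,34,45,15$. Let $P_0=\ker\theta$.

\begin{dfn}
A \emph{quadrilateral} consists of pairwise intersecting curves $u_1,\dots,u_4$ and twists $c_0,c_1,c_2,c_3,c_4=c_0$ with the same image under $\theta$, such that $c_{k-1}$ and $c_k$ commute with $T_{u_k}$. Its \emph{value} is $c_0^{-1}c_1\in P_0$.
\end{dfn}

\begin{lem}\label{values}
The group $P_0$ has a finite symmetric generating set consisting of values of quadrilaterals.
\end{lem}

\begin{proof}
Consider the elements $T_b^{-1}T_{b'}$, where the types of $b$ and $b'$ form one of the three identified pairs, in either order, and their arcs meet only in a common endpoint. These elements generate a normal subgroup of $P$. The twists $T_b$ and $T_{b'}$ belong to a pentagon, each member of which commutes with one of them. So in the quotient the twists of types $12,13,14,24,34$ are central. They generate $P$, so the quotient is abelian, and the normal subgroup is $P_0$.

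The group $P$ is a quotient of the right-angled Artin group on a $5$-cycle. A non-zero real character that factors through $\theta$ vanishes on at most one vertex of this cycle, so the remaining vertices span a connected and dominating subgraph. By \cite{MV} and \cite[Theorem B1]{BNS}, this implies that $P_0$ is finitely generated.

It remains to see that $T_b^{-1}T_{b'}$ is a value. Complete $b$ and $b'$ by an arc $e$ to a triangle which separates the two remaining punctures. Join these punctures by arcs $u_1$, $u_2$ and $u_4$ which cross only $e$, only $b$ and only $b'$ respectively, and put $u_3=T_e(u_1)$. These four curves are distinct and of the same type, so they intersect pairwise. Take $c_0,\dots,c_3$ to be the twists about $b$, $b'$, $T_e(b')$ and $T_e(b)$.
\end{proof}

Let $v_1,\dots,v_p$ be a cycle in the curve graph. A \emph{pattern} on it consists of indices
\[
i_1<j_1<i_2<i_3<i_4<j_2<j_3<j_4
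\]
and two quadrilaterals, with curves $v_{i_k}$ and $v_{j_k}$. If their values are $z$ and $z'$, the \emph{commutator} of the pattern is $zz'z^{-1}z'^{-1}$.

\begin{lem}\label{polygon}
There is an induced cycle $v_1,\dots,v_p$ in the curve graph, and a finite set of patterns on it, such that:
\begin{enumerate}
\item the twists $T_{v_s}$ generate $P$, and some index occurs in no pattern;
\item the commutators of the patterns normally generate $[P_0,P_0]$ in $P$, and the inverse of each is conjugate to one of them.
\end{enumerate}
\end{lem}

\begin{proof}
We use two ways of moving curves apart, both consequences of \cite{MM}. A high power of a pseudo-Anosov element moves any finite set of curves so that it intersects every member of another. Similarly, given a curve $v$, a high power of a pseudo-Anosov map of the four-holed sphere bounded by $v$ does the same for finite sets of curves other than $v$, while fixing $v$. We call the second operation \emph{turning about $v$}.

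Let $\mathcal Z$ be the generating set of Lemma \ref{values}, with a quadrilateral for each member. Choose $\psi\in P$ so that all curves of these quadrilaterals intersect all their images under $\psi$. Both $\mathcal Z$ and $\psi\mathcal Z\psi^{-1}$ generate $P_0$. So the commutators of $z\in\mathcal Z$ with $z'\in\psi\mathcal Z\psi^{-1}$ satisfy (2), and this remains true if each is conjugated separately. Conjugate the corresponding pairs of quadrilaterals so that all curves involved intersect pairwise, and are not among the curves of a fixed pentagon.

For each curve $v$ of that pentagon, the lantern relation writes $T_v$ as a product of three twists about pairwise intersecting curves disjoint from $v$. Turning about $v$, we make these three curves intersect all those chosen earlier, and differ from the curves of the pentagon. We now have a finite set of pairwise intersecting curves whose twists generate $P$. Order it so that each pair of quadrilaterals is interleaved as in a pattern.

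We join cyclically consecutive curves $u,v$ by paths, one pair at a time. Let $\mathcal F$ consist of the chosen curves and the vertices of the paths built so far, and let $B$ be a ball containing all neighbours of $\mathcal F$. Take a geodesic from $u$ of length greater than the diameter of $B$. After turning about $u$, its vertices other than $u$ intersect every member of $\mathcal F\smallsetminus\{u\}$. Do the same at $v$. By Wright \cite[Theorem 1.1]{Wri}, the union of any three consecutive spheres in the curve graph is connected, so the two far ends can be joined outside $B$. Thus there is a path from $u$ to $v$ whose interior vertices are at distance at least $2$ from $\mathcal F\smallsetminus\{u,v\}$. Take a shortest such path. The union of these paths is an induced cycle, and their interior vertices occur in no pattern.
\end{proof}

For a prime $q$, let $\Pi$ be the quotient of $P$ by the $q$-th powers of all Dehn twists. Let $\Gamma$ be the kernel of the map $\Pi\to(\Z/q)^2$ induced by $\theta$. It is the image of $P_0$.

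\begin{prop}\label{manifold}
For all sufficiently large primes $q$ the following hold.
\begin{enumerate}
\item $\Gamma$ is the fundamental group of a compact complex surface $M$ with a locally $\CAT(-1)$ metric. In particular $M$ is aspherical, and $\Gamma$ is torsion-free and tame.
\item $H_1(\Gamma;\Z)$ is a finite $q$-group.
\item If $b\neq b'$ are conjugates in $\Pi$ of the same twist, then every non-empty alternating product of powers $b^k$ and $b'^{\,k}$ with $3\leq|k|\leq q-3$ is non-trivial.
\end{enumerate}
Moreover, each non-trivial element of $P$ is non-trivial in $\Pi$ for all large $q$.
\end{prop}

\begin{proof}
(1) The group $P$ is the fundamental group of the moduli space $M_{0,5}$. The boundary of $\overline M_{0,5}$ consists of ten smooth curves with normal crossings. Their meridians are the twists, and two of them cross when their types are disjoint. For large $q$, crossing meridians have independent images in $(\Z/q)^2$. So the corresponding branched cover $M$ of $\overline M_{0,5}$ is smooth, and $\pi_1(M)=\Gamma$.

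The orbifold with underlying space $\overline M_{0,5}$ and order $5$ along all ten curves is a quotient of the complex hyperbolic plane $B=\{|z_1|^2+|z_2|^2<1\}$, and the curves lift to complex lines that are disjoint or orthogonal \cite{Hir,DM}. Normalise the curvature to be at most $-1$, and pull the length metric back to $M$. Let $B_\infty$ be the completion of the universal cover of $B\smallsetminus\{z_1z_2=0\}$. On it the arguments of $z_1$ and $z_2$ are real-valued, and it is $\CAT(-1)$ by \cite{All}. The local model for $M$ is the quotient $B_q$ in which both arguments are read modulo $2\pi q/5$.

A geodesic in $B_\infty$ which misses $\{z_1=0\}$ meets the convex set $\{z_2=0\}$ in an interval. It therefore consists of at most three pieces which project to geodesics in $B$. Along each piece $z_1$ stays on a circle or a line, so its argument changes by at most $6\pi$ in total. Now lift a geodesic triangle in $B_q$ to $B_\infty$, by lifting the two arguments separately. If the triangle meets $\{z_i=0\}$, we can close up the lift of the argument of $z_i$ there. Otherwise that argument changes by a multiple of $2\pi q/5$ of size at most $18\pi$, and so it closes up when $q>45$. The triangle thus lifts to a geodesic triangle with the same side lengths. Since $B_\infty\to B_q$ does not increase distances, $B_q$ is $\CAT(-1)$.

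(2) Let $\F$ be an algebraically closed field of characteristic other than $q$. Then $H^1(\Gamma;\F)$ is the sum of the groups $H^1(\Pi;\F_\chi)$ over the characters $\chi$ of $(\Z/q)^2$. The summand with $\chi=1$ vanishes, because $\Pi$ is generated by elements of order $q$. If $\chi\neq1$, then $\chi$ is trivial on at most one member of the pentagon of types $12,23,34,45,15$. Adjust a cocycle $\beta$ by a coboundary so that it vanishes on one member on which $\chi$ is non-trivial. For commuting $a$ and $b$ we have $(1-\chi(b))\beta(a)=(1-\chi(a))\beta(b)$. Going round the $5$-cycle in both directions shows that $\beta=0$. Hence $H^1(\Gamma;\F)=0$ for every such $\F$.

(3) In the universal cover of $M$, the elements $b$ and $b'$ fix components $V$ and $V'$ of the preimage of the same smooth curve. These are distinct, since the pointwise stabiliser of such a component injects into $(\Z/q)^2$. They are therefore disjoint convex sets, and by cocompactness there is a shortest segment $I$ between them. Near its endpoint on $V$, the segment lies in the fibre of the nearest point projection to $V$. In the local model this fibre is a convex $2$-dimensional cone of angle $2\pi q/5$, which $b$ rotates through $2\pi/5$. So $I\cup b^kI$ is a geodesic for $3\leq|k|\leq q-3$, and the same holds for $b'$. For an alternating product $g_1\cdots g_j$, the segments $I,g_1I,\dots,g_1\cdots g_jI$ form a local geodesic. Hence the product moves $I$.

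Finally, $P$ is a direct factor of a pure braid group, so it is residually torsion-free nilpotent \cite{FR}. A non-trivial element therefore survives in a group of unitriangular integer matrices. For large $q$ it survives in the reduction modulo $q$, which has exponent $q$.
\end{proof}

\section{Surface subgroups}\label{sec surfaces}

Fix the cycle of Lemma \ref{polygon}, and put $S=\{1,\dots,p\}$, read cyclically. Let $W$ be the right-angled Coxeter group on this cycle, and let $Z$ be its Cayley graph. For $I\subseteq S$ we write $W_I$ for the subgroup generated by $I$, and $\pr_I$ for the retraction onto it. Put $\lk s=\{s-1,s+1\}$ and $H_s=W_{S\smallsetminus\{s\}}$. The cosets $wH_s$ are called \emph{regions}. The edge from $w$ to $ws$ \emph{separates} the regions $wH_s$ and $wsH_s$, and it changes no other region.

We first need finite quotients of $W$ in which the regions are in general position. The use of retractions for this purpose follows Haglund--Wise \cite{HW}.

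\begin{lem}\label{finite}
There is $\sigma=\sigma(p)$ such that for each $r\geq10$ the group $W$ has a normal subgroup $K\leq[W,W]$, of index at most $e^{\sigma r}$, with the following property. Let $(A,B)$ be a pair $(W_I,W_J)$ or a pair $(H_s,sH_ss)$. Then $AK\cap BK=(A\cap B)K$, and each $g\in ABK$ with $|g|\leq r$ can be written as $g=ab$, where $a\in A$, $b\in B$ and $|a|\leq|g|$.
\end{lem}

\begin{proof}
Suppose that $\alpha$ and $\beta$ are commuting retractions onto $A$ and $B$, defined on a subgroup containing $K$, and that they preserve $K$. If $a\equiv b$ modulo $K$, then $a\equiv\alpha\beta(b)\in A\cap B$. This gives the first assertion. If $g\in ABK$, then
\[
g\equiv\alpha(g)\cdot\alpha\beta(g)^{-1}\beta(g)\pmod K.
\]
For the retractions below we have $|\alpha(g)|\leq|g|$, and the two sides differ by an element of length at most $4|g|+4$. So the second assertion follows if $K$ has no non-trivial element of length at most $5r$.

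For $(W_I,W_J)$ we use $\pr_I$ and $\pr_J$. The words with an even number of letters $s$ form the subgroup $H_s*_{W_{\lk s}}sH_ss$. Let $\alpha_s$ be its retraction onto $H_s$ that sends $shs$ to $\pr_{\lk s}(h)$. For $(H_s,sH_ss)$ we use $\alpha_s$ and its conjugate by $s$.

Define subgroups $K_J\leq W_J$ by induction on $|J|$. An element $w\in[W_J,W_J]$ lies in $K_J$ if it is trivial in the Tits representation of $W$ modulo $(2p)^{5r}+2$, and if for all $s\in J$ the elements $\pr_{J\smallsetminus\{s\}}(w)$, $\alpha_s(w)$ and $\alpha_s(sws)$ lie in $K_{J\smallsetminus\{s\}}$. By induction $K_J$ is normal in $W_J$, and its index is at most a power of the modulus with exponent depending only on $p$.

We also have $K_{J\smallsetminus\{s\}}\leq K_J$, again by induction. Indeed, on $W_{J\smallsetminus\{s\}}$ the three maps associated with $s$ are standard retractions, and those associated with $t\neq s$ are the maps used to define $K_{J\smallsetminus\{s\}}$. So $K=K_S$ is preserved by all our retractions. Matrices of elements of length at most $5r$ have entries of size at most $(2p)^{5r}$, so $K$ contains no such element except $1$.
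\end{proof}

In particular, a geodesic of length at most $r$ in $Z$ meets each set $KwW_I$ in a subsegment, and the distinct regions it visits are distinct modulo $K$.

\begin{lem}\label{fresh}
Let $1\leq\ell\leq r/100$, and let $\gamma$ and $\gamma'$ be $\ell$-far geodesics in $(Z,K)$. Of the four regions separated by two consecutive edges of $\gamma$, at least one is not visited by $\gamma'$, even modulo $K$.
\end{lem}

\begin{proof}
Translate so that the two edges join $1$ to $s$ and to $t$. Let $u$ be the initial vertex of $\gamma'$, and suppose that $\gamma'$ visits all four regions. Then $ug_1\in H_sK$ and $ug_2\in sH_sK$ for some $g_1,g_2$ of length at most $\ell$. So $g_1^{-1}g_2s\in H_s(sH_ss)K$, and this element equals $ab$ with $a\in H_s$, $b\in sH_ss$ and $|a|\leq2\ell+1$. With $g=g_1a$ we obtain
\[
ug\in H_sK\cap sH_ssK=W_{\lk s}K,\qquad|g|\leq3\ell+1.
\]
Similarly $ug'\in W_{\lk t}K$ with $|g'|\leq3\ell+1$. Then $g^{-1}g'=a'b'$ with $a'\in W_{\lk s}$, $b'\in W_{\lk t}$ and $|a'|\leq6\ell+2$. Hence $uga'\in W_{\lk s\cap\lk t}K$. The set $\lk s\cap\lk t$ has at most one element, so $\dist(u,K)\leq9\ell+4$. This contradicts $\ell$-farness.
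\end{proof}

We now fix our constants. The order of the choices matters.

\begin{itemize}
\item By Koberda \cite{Kob} there is $n\geq2$ such that the elements $a_s=T_{v_s}^n$ of $P$ generate the right-angled Artin group on our cycle.
\item Put $\lambda=100p$. Let $c=c(2\lambda)$ be given by Corollary \ref{gap}, put $\kappa=c/(10(\lambda+1))$, and let $\epsilon=\epsilon(1,\kappa)$ be given by Proposition \ref{random}.
\item Choose $m\geq4p$ large enough for Corollary \ref{gap}, and such that $e^\sigma\leq m^{2\epsilon}$. Put $d=m^2$ and $\mathcal A=\{a_s^k: s\in S,\ 0<|k|<2m\}$.
\item Let $\mathcal H$ be the finite set of pairs $(s,h)$ in which $h\in P$ is a product of fewer than $\lambda$ members of $\mathcal A$ and does not commute with $a_s$. Let $q>2mn+3$ be any prime large enough for Proposition \ref{manifold}, and such that $h$ and $a_s$ do not commute in $\Pi$ for any $(s,h)\in\mathcal H$.
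\end{itemize}

The set $\mathcal A$ generates $\Pi$ and has at most $d$ elements. We use it to measure lengths. For $(s,h)\in\mathcal H$, let $\nu_{s,h}$ be the uniform measure on the elements
\[
a_s^k\,(ha_sh^{-1})^{-k}\in\Gamma,\qquad k=0,2,\dots,2m-2.
\]
They have length at most $2\lambda$. By Proposition \ref{manifold}(3), those with $k\neq0$ freely generate a free group. So $\|\nu_{s,h}\|=2\sqrt{m-1}/m$ by \cite{AO}. Let $N_1$ be the normal subgroup of $\Gamma$ which Corollary \ref{gap} provides for these measures.

\begin{prop}\label{surface}
Let $Q=\Gamma/N$ be tame, with $N\supseteq N_1$. Let $x\in N\cap[\Gamma,\Gamma]$, and let $F\subseteq Q$ be finite. Then there are a closed orientable surface $\Sigma$ of genus at least $2$, a disc $O\subset\Sigma$, and a homomorphism $\pi_1(\Sigma\smallsetminus O)\to\Gamma$ sending the boundary loop to $x$, with the following property. The induced map $\pi_1(\Sigma)\to Q$ is injective, and its image $K$ satisfies $K^+=K$ and defines a step that respects $F$.
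\end{prop}

\begin{proof}
The Davis complex of $W$ is a plane tiled by squares, with $p$ squares at each vertex. Truncating all its vertices gives a cell structure $\Omega$ on the plane with vertex set $W\times S$. There is a \emph{short} edge from $(w,s)$ to $(w,s+1)$, and a \emph{long} edge from $(w,s)$ to $(ws,s)$. The $2$-cells are a $p$-gon $O_w$ for each $w\in W$, and an octagon for each square.

Let $\xi$ be an integer-valued function on the regions. Let $y\colon W\times S\to\Gamma$ be a function such that $y(w,s)=y(ws,s)$ and $y(w,s)$ commutes with $a_s$. Label the short edge from $(w,s)$ by $y(w,s)$, and the long edge from $(w,s)$ by
\[
a_s^{\xi(wsH_s)-\xi(wH_s)}.
\]
With $t=s+1$, $y=y(w,s)$ and $y'=y(wt,s)$, the boundary of an octagon has a label of the form
\[
a_s^{i}\,y\,a_t^{j}\,y'^{-1}a_s^{-i}\,y'\,a_t^{-j}\,y^{-1},
\]
which is trivial. The boundary of $O_w$ has label $y(w,1)\cdots y(w,p)$. Modulo $\Gamma$, the labels are the coboundary of the function $w\mapsto\sum_s\xi(wH_s)\theta(a_s)$.

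\smallskip
\noindent\textbf{Step 1: the boundary.}
Consider a pattern, with index sets $I=\{i_1,\dots,i_4\}$ and $J=\{j_1,\dots,j_4\}$ and twists $c_k$ and $c'_k$. To \emph{place} it at $w_0\in W$ is to set
\[
y(w,i_k)=c_{k-1}^{-1}c_k\quad(w\in w_0W_I),\qquad y(w,j_k)=c_{k-1}'^{-1}c'_k\quad(w\in w_0W_J).
\]
We call $w_0W_I$ and $w_0W_J$ \emph{special} cosets. All values of $y$ not specified in this way are $1$. If $w$ lies in exactly one special coset, then the label of $O_w$ telescopes to $1$. The two cosets above meet only in $w_0$, and by the order of the indices the label of $O_{w_0}$ is the commutator of the pattern.

Choose a word $\mathbf t$ of even length in $S$ which contains every letter, and in which cyclically consecutive letters are distinct and do not commute. Its powers trace a geodesic in $Z$. Follow this geodesic by an embedded path $\beta$ in $\Omega$ which is invariant under $\mathbf t$. For a large integer $b$, place patterns at $w_i=\mathbf t^{bi}$, for $1\leq i\leq j$. Since some letter occurs in no pattern, the special cosets belonging to different $w_i$ are disjoint, and the geodesic meets those belonging to $w_i$ only within one period of $w_i$.

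As $\mathbf t$ preserves orientation, the cells $O_{w_i}$ all lie on the same side of $\beta$. Let $\beta_i$ be the loop which follows $\beta$ from a fixed starting point to $O_{w_i}$, goes round that cell, and returns. For a suitable orientation, a loop enclosing all these cells is homotopic in their complement to $\beta_1\cdots\beta_j$. The label of $\beta_i$ is a conjugate of the $i$-th commutator or of its inverse, with the same sign for all $i$.

For each $s$ a geodesic never returns to a coset of $H_s$ that it has left. So by choosing $\xi$ we can give the long edges of $\beta$ any exponents we like. Give exponent $0$ to those within one period of some $w_i$. The remaining periods have trivial labels on their short edges, and the $a_s$ generate $\Pi$. Hence, taking $b$ large, we can give the conjugating elements any prescribed values in $\Pi$. By Lemma \ref{polygon}(2), we can therefore choose the patterns and $\xi$ so that $\beta_1\cdots\beta_j$ has label $x$.

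Let $D$ be a subcomplex of $\Omega$, homeomorphic to a disc, which contains these loops and cells. Call a region \emph{frozen} if it contains some $w$ for which $O_w$ meets $D$. We keep the values of $\xi$ on the finitely many frozen regions. The label of $\partial D$ is conjugate in $\Pi$ to $x$. Working from the leaves of a maximal tree in the dual graph of $D$, we relabel the interior edges of $D$ so that all its $2$-cells have trivial label except for one, which we call $O$. The label of $\partial O$ is $h^{-1}xh$ for some $h\in\Pi$. None of this depends on $r$.

\smallskip
\noindent\textbf{Step 2: the random surface.}
Let $r$ be large, and take $K$ from Lemma \ref{finite}. It is torsion-free and preserves orientation, so $\Sigma=K\backslash\Omega$ is a closed orientable surface of genus at least $2$. The disc $D$ embeds in $\Sigma$, and the frozen regions are distinct modulo $K$. By Lemma \ref{finite}, the special cosets meet each other, and meet $D$, in the same way modulo $K$ as they do in $W$. In particular the two special cosets through $w_i$ meet modulo $K$ only in $w_i$. So we can extend $y$, the frozen values of $\xi$, and the new labels in $D$, all $K$-invariantly. From now on the words special and frozen include $K$-translates.

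Each remaining $K$-orbit of regions $wH_s$ is given an independent random value of $\xi$. This value is uniform on the $m$ members of $\{0,\dots,2m-1\}$ that have the same parity as the number of letters $s$ in $w$.

Every $2$-cell of $\Sigma$ other than $O$ has trivial label, and every loop has label in $\Gamma$. Conjugating by $h$, we obtain a homomorphism $\pi_1(\Sigma\smallsetminus O)\to\Gamma$ which sends the boundary loop to $x$. As $x\in N$, it induces $\phi\colon K\to Q$. Sending the base vertex of $O$ to $Nh$ gives an equivariant map from the vertices of $\Omega$ to $N\backslash\Pi$.

Identify $w\in W$ with the vertex $(w,1)$. Label the edge of $Z$ from $w$ to $ws$ by the label of the path that follows short edges from $(w,1)$ to $(w,s)$, crosses to $(ws,s)$, and follows short edges back to $(ws,1)$. This is a random labelling of $(Z,K)$. We check the hypotheses of Proposition \ref{random} with $L=1$. Condition (a) holds by the choice of $m$.

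Call an edge of $Z$ \emph{exceptional} if its path meets $KD$, if it enters or leaves a special coset, or if one of the two regions it separates is frozen. A geodesic of length at most $r/100$ has boundedly many exceptional edges, and their labels lie in a fixed finite set. Any other edge, with letter $s$, has a long edge labelled $a_s^k$ with $k$ odd and $|k|<2m$. Its own label is $a_s^k$ if it lies in no special coset. If it lies in the special coset of a quadrilateral with twists $c_0,\dots,c_4$, and $s$ is the index of $u_i$, then its label is
\[
(c_0^{-1}c_{i-1})\,a_s^k\,(c_0^{-1}c_{i-1})^{-1}=c_0^{-1}a_s^kc_0.
\]
Along a run of non-exceptional edges the conjugating element does not change. This proves (b).

\smallskip
\noindent\textbf{Step 3: the estimate.}
Let $\gamma$ and $\gamma'$ be as in (c), and let $t$ be the length of $\gamma$. Call a region \emph{brief} if $\gamma$ enters it by some edge and leaves it at most $\lambda$ edges later. Its \emph{interval} consists of these two edges and those between them. For each $s$, at most $t/\lambda+2$ of the cosets of $H_s$ visited by $\gamma$ are not brief. So all but $t/50+4p$ of the edges of $\gamma$ separate two brief regions.

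Divide $\gamma$ into consecutive pairs of edges, and apply Lemma \ref{fresh} to each pair whose four regions are brief. A region arises from at most two pairs. So there are at least $t/5-C$ brief regions which $\gamma'$ does not visit modulo $K$, where $C$ denotes a constant independent of $r$. Their intervals begin with distinct edges and have at most $\lambda+1$ edges each. We can therefore select at least $t/(5(\lambda+1))-C$ of them whose intervals are disjoint and contain no exceptional edge.

Condition on the values of $\xi$ on all other orbits of regions. This determines $\omega(\gamma')$, and the label of every edge of $\gamma$ except the first and last of each selected interval. Let $U=wH_s$ be a selected region. Its interval spells a reduced word $st_1\cdots t_ls$ with $l<\lambda$. Up to multiplication on both sides by fixed elements, the label of the interval is
\[
a_s^{\xi(U)}\,g\,a_s^{-\xi(U)},\qquad g=a_{t_1}^{k_1}\cdots a_{t_l}^{k_l},
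\]
where the $k_i$ are fixed and odd. Since the word is reduced, some $t_i$ does not commute with $s$. By the normal form in the right-angled Artin group, $g$ does not commute with $a_s$ in $P$, and so $(s,g)\in\mathcal H$. Thus the law of the label is a two-sided translate of $\nu_{s,g}$. By Corollary \ref{gap}, it has norm at most $m^{-c}$ on $\ell^2(N\backslash\Pi)$.

The labels of the selected intervals are independent. The conditional probability in (c) is a matrix coefficient of a product of these operators and of unitaries, so it is at most
\[
m^{-c(t/(5(\lambda+1))-C)}=m^{cC}d^{-\kappa t}.
\]
This proves (c), and Proposition \ref{random} finishes the proof.
\end{proof}

\section{Dimension $4$}

Put $R=\Z[1/q]$. Recall that $G$ is an \emph{oriented $\PD nR$ group} if it is of type $\mathtt{FP}$ over $R$, and $H^*(G;RG)$ is the trivial module $R$ concentrated in degree $n$.

\begin{dfn}
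A normal subgroup $N$ of $\Gamma$ is \emph{admissible} if $Q=\Gamma/N$ is tame, the finite subgroups of $Q$ are $q$-groups, $H_1(N;R)$ is a finitely generated projective $RQ$-module, and $H_i(N;R)=0$ for all $i\geq2$.
\end{dfn}

The trivial subgroup is admissible. Let $N$ be admissible, and let $Q\to Q'=\Gamma/N'$ be a step with kernel $E=N'/N$. In the Lyndon--Hochschild--Serre spectral sequence of $N\to N'\to E$, only the bottom row and the term $H_0(E;H_1(N;R))$ can be non-zero. So $H_i(N';R)=H_i(E;R)$ for $i\geq3$, and there is an exact sequence of $RQ'$-modules
\begin{multline}\label{sequence}
0\to H_2(N';R)\to H_2(E;R)\xrightarrow{\ \partial\ }RQ'\otimes_{RQ}H_1(N;R)\\
\to H_1(N';R)\to H_1(E;R)\to0.
\end{multline}
By Theorem \ref{sc}(2), for $i\geq1$ the module $H_i(E;R)$ is the sum of the modules induced from the $R[K_j^+/K_j]$-modules $H_i(K_j;R)$. We use three kinds of step.

\begin{itemize}
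\item \emph{Free steps.} Here $H_1(E;R)$ is free of finite rank and the higher homology of $E$ vanishes. So $N'$ is admissible, and the first homology gains a free summand. In particular $N_1$ is admissible.
\item \emph{Power steps.} Let $u$ generate a maximal infinite cyclic subgroup of $Q$. For $K=\langle u^{q^k}\rangle$ we have $K^+=\langle u\rangle$, and $\Delta$ is finite and independent of $k$. So for large $k$ we obtain a step. Now $H_1(E;R)=R[Q'/\langle u\rangle]$ is projective, because $q$ is invertible in $R$. Again $N'$ is admissible.
\item \emph{Surface steps.} Suppose that $N\supseteq N_1$, and that the class of $x\in N\cap[\Gamma,\Gamma]$ freely generates a direct summand of $H_1(N;R)$. Apply Proposition \ref{surface}. Then $H_2(E;R)$ is freely generated by the fundamental class of $\Sigma$, the module $H_1(E;R)$ is free of finite rank, and $H_i(E;R)=0$ for $i\geq3$. The map $\pi_1(\Sigma\smallsetminus O)\to N'$ lifts the inclusion $K\to E$. By naturality of the transgression, $\partial$ sends the fundamental class to the class of $x$, up to sign. So $\partial$ is split injective, and \eqref{sequence} shows that $N'$ is admissible and that $x$ dies in $H_1(N';R)$.
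\end{itemize}

\begin{lem}\label{kill}
Let $N\supseteq N_1$ be admissible, and let $F\subseteq\Gamma/N$ be finite. Finitely many free steps and surface steps, all respecting $F$, produce an admissible $N'$ for which the map $H_1(N;R)\to H_1(N';R)$ is zero.
\end{lem}

\begin{proof}
Write $A=H_1(N;R)$, and choose a module $A'$ with $A\oplus A'$ free, of rank $k$ say. Perform $k$ steps as in Corollary \ref{onto}, each killing one cyclic subgroup. Suppressing the extension of scalars, the first homology of the kernel becomes
\[
A\oplus(RQ)^k\cong(A\oplus A')\oplus A.
\]
So the image of $H_1(N;R)$ lies in a free direct summand of rank $k$.

Take a basis of this summand. After multiplication by a power of $q$, the first basis element is the class of an element $x$ of the kernel. By Proposition \ref{manifold}(2), after a further such multiplication we have $x\in[\Gamma,\Gamma]$. A surface step kills this basis element. By \eqref{sequence}, the other $k-1$ remain a basis of a free direct summand, and we repeat.
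\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Enumerate the pairs $(u_k,v_k)$ of elements of $\Gamma$. Starting from $N_1$, we construct admissible subgroups $N_1\leq N_2\leq\cdots$, with quotients $Q_k$, and finite sets $F_1\subseteq F_2\subseteq\cdots$ of $\Gamma$. We choose $F_k$ to contain $u_k$, a commutator that is non-trivial in $Q_k$, and at least $k$ elements that are distinct in $Q_k$. We pass from $N_k$ to $N_{k+1}$ by the following steps, all respecting the image of $F_k$.
\begin{enumerate}
\item If $u_k$ and $v_k$ generate a non-cyclic subgroup of $Q_k$, make this subgroup surject, using Corollary \ref{onto}.
\item Only when constructing $G_2$: if $u_k$ has infinite order, make its order finite by a power step.
\item Apply Lemma \ref{kill}.
\end{enumerate}
Let $N$ be the union of the $N_k$, and let $G=\Gamma/N$.

Homology commutes with direct limits, so $N$ is acyclic over $R$. Since $M$ is aspherical, so is its cover $\widehat M$ with fundamental group $N$, and hence $\widehat M$ is acyclic over $R$. The group $G$ acts freely and cocompactly on $\widehat M$, preserving the complex orientation. The cellular chain complex of $\widehat M$ is therefore a finite free resolution of $R$ over $RG$, and
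\[
H^i(G;RG)\cong H^i_c(\widehat M;R)\cong H_{4-i}(\widehat M;R).
\]
So $G$ is an oriented $\PD4R$ group.

By the choice of the $F_k$, the group $G$ is infinite and non-abelian. It has property (T), being a quotient of $Q_1$. By Theorem \ref{sc}(3), the group $G_1$ is torsion-free and $G_2$ is a $q$-group.

Let $u\in\Gamma$ be non-trivial in $G$. For all large $k$ we have $u\in F_k$, and in the case of $G_2$ the image of $u$ in $Q_k$ has finite order. By Theorem \ref{sc}(4), the centraliser of $u$ in $G$ is then the image of its centraliser in $Q_k$, and so it is cyclic. Any two elements of $G$ generate either $G$ or a cyclic group. Hence a proper subgroup is abelian. If it is non-trivial, it lies in the centraliser of a non-trivial element, and so is cyclic.

Finally, a non-trivial proper normal subgroup would be cyclic, and its centraliser would be cyclic of finite index. But an infinite virtually cyclic group does not have property (T). So $G$ is simple.
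\end{proof}

\begin{proof}[Proof of Corollary \ref{main cor}]
Choose $q$ different from the characteristic of $\F$. The group $G_1\times\Z^{n-4}$ acts freely and cocompactly, preserving orientation, on the $\F$-acyclic manifold $\widehat M\times\R^{n-4}$. So it is an oriented $\PD n\F$ group. It is torsion-free, and it is not amenable because $G_1$ is an infinite group with property (T). A non-abelian free subgroup would meet the centre trivially, and so would embed in $G_1$, which is impossible.
\end{proof}

\begin{rmk}\label{limits}
A finitely presented $G$ would equal some $Q_k$, and would then contain free subgroups. So our groups are not finitely presented, and they are not fundamental groups of closed manifolds.

The prime $q$ cannot be removed from the argument. The group $\Gamma$ surjects onto $(\Z/q)^3$, while $G$ is perfect, so $N$ is not acyclic over $\Z$. For $G_2$ some prime must be inverted in any case, as groups of finite cohomological dimension over $\Z$ are torsion-free. We do not know whether a Poincar\'e duality group over $\Z$ can be a Tarski monster.
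\end{rmk}

\begin{thebibliography}{DGO17}

\bibitem[AO76]{AO} C. A. Akemann and P. A. Ostrand, \emph{Computing norms in group $C^*$-algebras}, Amer. J. Math. \textbf{98} (1976).

\bibitem[All00]{All} D. Allcock, \emph{Asphericity of moduli spaces via curvature}, J. Differential Geom. \textbf{55} (2000).

\bibitem[AD08]{AD} G. Arzhantseva and T. Delzant, \emph{Examples of random groups}, preprint (2008).

\bibitem[BB97]{BeBr} M. Bestvina and N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. \textbf{129} (1997).

\bibitem[BNS87]{BNS} R. Bieri, W. D. Neumann and R. Strebel, \emph{A geometric invariant of discrete groups}, Invent. Math. \textbf{90} (1987).

\bibitem[BB19]{BoBo} M. Boileau and S. Boyer, \emph{On the Tits alternative for $PD(3)$ groups}, Ann. Fac. Sci. Toulouse Math. \textbf{28} (2019).

\bibitem[Bow04]{Bow} B. H. Bowditch, \emph{Planar groups and the Seifert conjecture}, J. Reine Angew. Math. \textbf{576} (2004).

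\bibitem[BL20]{BL} T. Brown and I. J. Leary, \emph{Groups of type $FP$ via graphical small cancellation}, preprint (2020).

\bibitem[CDP90]{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.

\bibitem[Cou14]{Cou} R. Coulon, \emph{On the geometry of Burnside quotients of torsion free hyperbolic groups}, Internat. J. Algebra Comput. \textbf{24} (2014).

\bibitem[DGO17]{DGO} F. Dahmani, V. Guirardel and D. Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017).

\bibitem[Dav98]{Dav} M. W. Davis, \emph{The cohomology of a Coxeter group with group ring coefficients}, Duke Math. J. \textbf{91} (1998).

\bibitem[DM86]{DM} P. Deligne and G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986).

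\bibitem[DG08]{DG} T. Delzant and M. Gromov, \emph{Courbure m\'esoscopique et th\'eorie de la toute petite simplification}, J. Topol. \textbf{1} (2008).

\bibitem[EL83]{EL} B. Eckmann and P. Linnell, \emph{Poincar\'e duality groups of dimension two, II}, Comment. Math. Helv. \textbf{58} (1983).

\bibitem[EM80]{EM} B. Eckmann and H. M\"uller, \emph{Poincar\'e duality groups of dimension two}, Comment. Math. Helv. \textbf{55} (1980).

\bibitem[FR88]{FR} M. Falk and R. Randell, \emph{Pure braid groups and products of free groups}, Contemp. Math. \textbf{78} (1988).

\bibitem[FM12]{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem[FFS25]{FFS} F. Fournier-Facio and B. Sun, \emph{Dimensions of finitely generated simple groups and their subgroups}, arXiv:2503.01987.

\bibitem[Gro03]{Gro} M. Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003).

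\bibitem[GT87]{GT} M. Gromov and W. Thurston, \emph{Pinching constants for hyperbolic manifolds}, Invent. Math. \textbf{89} (1987).

\bibitem[HW08]{HW} F. Haglund and D. T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008).

\bibitem[Hil16]{Hil} J. A. Hillman, \emph{Some questions on subgroups of $3$-dimensional Poincar\'e duality groups}, arXiv:1608.01407.

\bibitem[Hir83]{Hir} F. Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, Arithmetic and geometry, Vol. II, Progr. Math. 36, Birkh\"auser, 1983.

\bibitem[KK20]{KK} D. Kielak and P. Kropholler, \emph{Isoperimetric inequalities for Poincar\'e duality groups}, arXiv:2008.07812.

\bibitem[Kob12]{Kob} T. Koberda, \emph{Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem[Lea18]{Lea} I. J. Leary, \emph{Uncountably many groups of type $FP$}, Proc. London Math. Soc. \textbf{117} (2018).

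\bibitem[LPS88]{LPS} A. Lubotzky, R. Phillips and P. Sarnak, \emph{Ramanujan graphs}, Combinatorica \textbf{8} (1988).

\bibitem[MM99]{MM} H. A. Masur and Y. N. Minsky, \emph{Geometry of the complex of curves I: hyperbolicity}, Invent. Math. \textbf{138} (1999).

\bibitem[MV95]{MV} J. Meier and L. VanWyk, \emph{The Bieri--Neumann--Strebel invariants for graph groups}, Proc. London Math. Soc. \textbf{71} (1995).

\bibitem[OW07]{OW} Y. Ollivier and D. T. Wise, \emph{Kazhdan groups with infinite outer automorphism group}, Trans. Amer. Math. Soc. \textbf{359} (2007).

\bibitem[Ols93]{Ols} A. Yu. Olshanskii, \emph{On residualing homomorphisms and $G$-subgroups of hyperbolic groups}, Internat. J. Algebra Comput. \textbf{3} (1993).

\bibitem[Sap14]{Sap} M. Sapir, \emph{A Higman embedding preserving asphericity}, J. Amer. Math. Soc. \textbf{27} (2014).

\bibitem[Sil03]{Sil} L. Silberman, \emph{Addendum to ``Random walk in random groups'' by M. Gromov}, Geom. Funct. Anal. \textbf{13} (2003).

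\bibitem[Wri23]{Wri} A. Wright, \emph{Spheres in the curve graph and linear connectivity of the Gromov boundary}, arXiv:2304.03004.

\end{thebibliography}

\end{document}
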